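\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\lin}{\phi_{\mathrm{lin}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\title{On the Gibbs measure of energy-critical equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

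\begin{document}

\begin{abstract}
We study $k$-equivariant wave maps from $\R^{1+2}$ into $\mathbb{S}^2$, with no obstacle. The equation and its Gibbs measure are both invariant under scaling, and typical data cover the sphere infinitely often in every neighborhood of the origin. For each $k\geq 1$ and all sufficiently high temperatures, we prove that the solutions of regularized equations converge in probability, globally in time. The limit does not depend on the cutoff, and it defines a scale-invariant flow which preserves the Gibbs measure. The proof is an induction on scales, in which incoming thermal radiation averages out a marginal mode.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A wave map from $\R^{1+2}$ into the unit sphere $\mathbb{S}^2\subseteq\R^3$ is a formal critical point of the action $\int (|\partial_t u|^2-|\nabla u|^2)\dd t\dd x$. We fix an integer $k\geq 1$ and consider $k$-equivariant maps, which in polar coordinates $(r,\omega)$ take the form
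\begin{equation}\label{eq:ansatz}
u(t,r,\omega)=\big(\sin\phi(t,r)\cos k\omega,\ \sin\phi(t,r)\sin k\omega,\ \cos\phi(t,r)\big).
\end{equation}
The angle $\phi$ then solves
\begin{equation}\label{eq:wm}
\partial_t^2\phi-\partial_r^2\phi-\frac1r\partial_r\phi+\frac{k^2}{2r^2}\sin(2\phi)=0,\qquad (\phi,\partial_t\phi)(0)=(\phi_0,\phi_1).
\end{equation}
The conserved energy
\begin{equation*}
\mathcal{E}(\phi_0,\phi_1)=\frac12\int_0^\infty\Big(\phi_1^2+(\partial_r\phi_0)^2+\frac{k^2}{r^2}\sin^2\phi_0\Big)\,r\dd r
\end{equation*}
is unchanged by the scaling $\mathsf{S}_\lambda(\phi_0,\phi_1)=(\phi_0(\lambda\,\cdot),\lambda\phi_1(\lambda\,\cdot))$, so \eqref{eq:wm} is energy-critical. Its topological solitons $2\arctan((r/\lambda)^k)$, called bubbles, run from one pole to the other. Solutions can blow up by concentrating a bubble at the origin \cite{KST08,RS10,RR12}. Jendrej and Lawrie \cite{JL21} proved soliton resolution: near the end of its lifespan, every finite-energy solution splits into radiation and finitely many bubbles.

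This article concerns \eqref{eq:wm} in thermal equilibrium. Our starting point is the work of Bringmann \cite{Bri22}, who constructed invariant Gibbs measures for equivariant wave maps outside of a ball in $\R^3$. The obstacle removes the origin and makes that problem subcritical. As a result, the Gibbs measures in \cite{Bri22} have densities with respect to Gaussian measures, and the flow on their support can be built by deterministic methods. Neither feature is available for \eqref{eq:wm}.

The invariance of Gibbs measures under dispersive equations goes back to \cite{Bou94,MV94,Zhi94}. Radial wave equations in the ball were treated in \cite{BT08,BB14} for energy-subcritical powers, and much more singular problems in \cite{Bou96,DNY24,BDNY24}. For wave maps without symmetry in dimension $1+1$, we refer to \cite{BLS24,BJ22,Bri24}. The well-posedness arguments in these articles use that the nonlinear effects become weak at small scales. For \eqref{eq:wm}, the Gibbs measure has the same scaling symmetry as the equation. All scales therefore look alike, and nothing is gained by shortening the time interval. To our knowledge, not even local dynamics near the origin have been constructed for these data.

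We now define the Gibbs measure, which is formally given by $\exp(-\beta\mathcal{E})\dd\phi_0\dd\phi_1$. Let
\begin{equation*}
V(x):=\tfrac{k^2}{2}\sin^2x,\qquad f(x):=V'(x)=\tfrac{k^2}{2}\sin(2x).
\end{equation*}
In the variable $s=\log r$, the static energy is $\int(\frac12(\partial_s\phi_0)^2+V(\phi_0))\dd s$. Let $\Upsilon>0$ be the ground state of $-\frac1{2\beta}\partial_x^2+\beta V$ on $\R/2\pi\Z$, normalized in $L^2$ of the uniform probability measure, and let $\lambda_\beta\in[0,\beta k^2/2]$ be its eigenvalue.

\begin{definition}[Gibbs measure]\label{def:gibbs}
Under the Gaussian measure $\mu^0_\beta$, the process $s\mapsto\phi_0(e^s)$ is a stationary Brownian motion on $\R/2\pi\Z$ with variance $1/\beta$ per unit length, and $\phi_1$ is an independent white noise on $L^2(r\dd r)$ with variance $1/\beta$. The Gibbs measure $\mu_\beta$ is the probability measure whose restriction to each interval $[\rho,R]\subseteq(0,\infty)$ has the density
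\begin{equation}\label{eq:density}
\Upsilon(\phi_0(\rho))\,\Upsilon(\phi_0(R))\,\Big(\frac R\rho\Big)^{\lambda_\beta}\exp\Big(-\beta\int_\rho^RV(\phi_0)\frac{\mathrm{d}r}{r}\Big)
\end{equation}
with respect to $\mu^0_\beta$. We identify $\phi_0$ with its continuous real-valued lift, modulo $2\pi$.
\end{definition}

Thus $\phi_0(e^s)$ is a stationary diffusion on the circle with bounded drift, and $\mu_\beta$ is invariant under $\mathsf{S}_\lambda$. By recurrence, the initial map travels between the poles infinitely often as $r\to0$. In this sense, it contains infinitely many bubbles.

To give a meaning to \eqref{eq:wm} at the origin, we regularize. A \emph{profile} is a Borel function $\chi\colon(0,\infty)\to[0,1]$ which vanishes on $(0,1]$ and equals one on $[2,\infty)$. We consider
\begin{equation}\label{eq:reg}
\partial_t^2\phi^\epsilon-\Delta_{\R^2}\phi^\epsilon+\chi(r/\epsilon)\,r^{-2}f(\phi^\epsilon)=0,\qquad(\phi^\epsilon,\partial_t\phi^\epsilon)(0)=(\phi_0,\phi_1).
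\end{equation}
The nonlinearity in \eqref{eq:reg} is bounded and globally Lipschitz. Hence \eqref{eq:reg} is globally well-posed in $(L^2_\loc\times H^{-1}_\loc)(\R^2)$, a space which contains $\mu_\beta$-almost all data. Let $u^\epsilon$ be the map \eqref{eq:ansatz} with angle $\phi^\epsilon$.

\begin{theorem}\label{thm:main}
For every $k\geq1$ there exists $\beta_0=\beta_0(k)>0$ such that, for all $0<\beta\leq\beta_0$, there is a measurable solution map $(\phi_0,\phi_1)\mapsto\phi\in C(\R\times(0,\infty))/2\pi\Z$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item (Global well-posedness) For $\mu_\beta$-almost all data, $\phi$ solves \eqref{eq:wm} in the sense of distributions on $\R\times(0,\infty)$. For every profile $\chi$, the maps $u^\epsilon$ converge as $\epsilon\to0$ to the map $u$ with angle $\phi$. The convergence holds in $L^2_\loc(\R^{1+2})$, in $\mu_\beta$-probability.
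\item (Invariance) The maps $\Phi_t(\phi_0,\phi_1):=(\phi,\partial_t\phi)(t)$ preserve $\mu_\beta$. For all $t,t'\in\R$ and $\lambda>0$, we have $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ and $\Phi_t\circ\mathsf{S}_\lambda=\mathsf{S}_\lambda\circ\Phi_{\lambda t}$ almost surely.
\end{enumerate}
\end{theorem}

\begin{remark}
High temperature is a large-data regime: the oscillation of $\phi_0$ on each dyadic shell is of size $\beta^{-1/2}$. By invariance, the solution almost surely has infinitely many bubbles at the origin at any given time. Theorem \ref{thm:main} shows that it is nevertheless a function of its initial data.
\end{remark}

\begin{remark}
We do not settle the case $\beta>\beta_0$. For all $\beta$, the compactness argument in Section \ref{sec:proof} produces stationary random solutions, but we do not know whether they are determined by their data at low temperatures. As usual in this subject, uniqueness in Theorem \ref{thm:main} refers to the limit of the regularized equations, and not to the class of all distributional solutions.
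\end{remark}

We next describe the proof. The difference of two solutions satisfies a wave equation whose potential has size $k^2/r^2$ and changes sign. In two dimensions there is no Hardy inequality to absorb it. At high temperature, the potential oscillates rapidly and is weak on average at each single scale. This alone does not suffice. Constants solve the free equation, so they feel all scales at once, and a negative inverse-square potential of any strength would create instabilities. Two further ideas are needed.

The first gives a stability estimate which is uniform in the cutoff (Section \ref{sec:stability}). We foliate spacetime by incoming light cones, so that the incoming radiation acts as a white noise. Seen from a small scale, a perturbation at a larger scale is almost a constant shift of $\phi$. The noise can imitate such a shift at little cost, while a shift by $\pi$ does not change the nonlinearity. Together, these facts force the mean response to constants to be small, which closes an induction on scales.

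The second removes the cutoff (Section \ref{sec:removal}). Stability does not exclude that the small scales exert a coherent force at the origin. Here we use the Hamiltonian structure. The derivative of an observable with respect to the cutoff is its Poisson bracket with a variation of the action. This variation is a time average over many small-scale oscillations and is therefore nearly deterministic. A Gaussian integration by parts turns its small variance into a Cauchy estimate.

Several of these ideas have precedents. Radiation is used as a noise in \cite{JP98}, and perturbations are traded for shifts of the noise in \cite{HM06}. The estimate at a single scale is in the spirit of regularization by noise \cite{Dav07,Le20}. The averaging of the phase is a dynamical relative of the irrelevance of periodic potentials in a rough phase \cite{FS81}. The integration by parts is the classical KMS condition \cite{GV75}, applied as in linear response theory \cite{Kub57}.

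\section{Preparations}\label{sec:prep}

\subsection{Notation}
We set $\sigma:=\beta^{-1/2}$ and $\alpha:=1/10$. In Sections \ref{sec:prep} and \ref{sec:stability}, implicit constants depend only on $k$ and on displayed subscripts. Elsewhere, they may also depend on $\beta$ and on test functions, but never on cutoffs or on the small parameters $\epsilon$ and $\rho$.

The advanced time is $v=t+r$. For a function $z(t,r)$, we write $z|_v(r):=z(v-r,r)$. The pairing $\langle\cdot,\cdot\rangle$ is taken with respect to $\mathrm{d}m:=\mathrm{d}t\dd r/r=\mathrm{d}v\dd r/r$, for which
\[
\mathcal{L}:=r^2(\partial_t^2-\partial_r^2-r^{-1}\partial_r)
\]
is symmetric. For a function $X$ on $(0,\infty)$ and a scale $\ell>0$, let
\begin{equation*}
\|X\|_\ell^2:=\int_0^\infty|X(r)|^2\Big(1+\frac r\ell\Big)^{-5/4}\frac{\mathrm{d}r}{\ell},\qquad\tn{X}_\ell^2:=\E\|X\|_\ell^2 .
\end{equation*}
For $\ell\leq L$, we have $(\ell/L)^{1/8}\|X\|_L\leq\|X\|_\ell\leq(L/\ell)^{1/2}\|X\|_L$.

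\subsection{The wave equation in advanced time}
The radial free wave with values $\Theta(t)$ on the axis is $\frac1\pi\int_0^\pi\Theta(t+r\cos x)\dd x$. In advanced time, this average becomes
\begin{equation*}
\cM[\Theta](v,r):=\frac1\pi\int_0^{2r}\frac{\Theta(v-y)}{\sqrt{y(2r-y)}}\dd y .
\end{equation*}
Let $E:=\cM[t_+^{-1/2}]$. This function vanishes for $v\leq0$ and is homogeneous of degree $-1/2$, and $E(1,\cdot)$ is bounded apart from a logarithmic singularity at $r=1/2$. Moreover,
\begin{equation}\label{eq:E}
(2r)^{-1/2}\leq E(v,r)\leq r^{-1/2}\quad(0<v\leq r),\qquad\|E(v,\cdot)\|_\ell^2\lesssim\ell^{-1}\log(2\ell/v)\quad(0<v\leq\ell).
\end{equation}

Let $\cG$ be the retarded Green's operator of $\mathcal{L}$. The free wave with data $(0,\delta_{r'}/r')$ has the axis values $\operatorname{sgn}(t)(t^2-r'^2)_+^{-1/2}$. Restricting it to the causal future of the source, we find
\begin{equation}\label{eq:G}
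\begin{aligned}
(\cG S)|_v(r)&=\iint G(v-v',r,r')\,S|_{v'}(r')\,\frac{\mathrm{d}v'\dd r'}{r'},\\
G(v,r,r')&=\one_{\{r'>r-v/2\}}\,\cM\big[t_+^{-1/2}(t+2r')^{-1/2}\big](v,r).
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:Gbound}
0\leq G(v,r,r')\leq\frac{E(v,r)}{\sqrt{2r'}},\qquad\int_0^vG(v',r,r')\dd v'\lesssim\log\Big(2+\frac v{r'}\Big).
\end{equation}
We write $\cG_aS:=\cG[\one_{\{v>a\}}S]$.

We also need the propagator $U_v$ for data on an incoming cone. Let $U_0$ be the identity. For $v>0$ and $r_*:=(r-v/2)_+$, let
\begin{equation}\label{eq:U}
U_vX(r):=\sqrt{r_*/r}\,X(r_*)+\int_{r_*}^\infty\cM\big[t_+^{1/2}(t+2r')^{-3/2}\big](v,r)\,X(r')\dd r' .
\end{equation}
We denote by $U_{\cdot-a}X$ the function on $\{v\geq a\}$ whose restriction to the cone $v$ is $U_{v-a}X$.

\begin{lemma}[Linear estimates]\label{lem:U}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $0<v\leq\ell$, then $\|U_vX\|_\ell\lesssim\log^{1/2}(2\ell/v)\|X\|_\ell$ and $\|\one_{r\geq\ell}U_vX\|_\ell\lesssim\|X\|_\ell$.
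\item If $v\geq\ell$ and $c:=U_vX(0+)$, then $|c|\lesssim\|X\|_v$ and $\|U_vX-c\|_\ell\lesssim(\ell/v)^{1/8}\|X\|_v$.
\item Let $X$ be supported in $(0,2\ell]$, let $v\geq\ell$, and let $1/2\leq\theta<1$. Then $U_vX$ is supported in $(0,2\ell+v/2]$ and $\|U_vX\|_{L^2(\mathrm{d}r)}\lesssim_\theta(v/\ell)^{1/2-\theta}\|X\|_{L^2(\mathrm{d}r)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Theta_X(t):=\int_0^\infty t_+^{1/2}(t+2r')^{-3/2}X(r')\dd r'$. The second term in \eqref{eq:U} is bounded by $\cM[\Theta_{|X|}]$, and $U_vX(r)=\cM[\Theta_X](v,r)$ for $r<v/2$.

(i) The first term in \eqref{eq:U} is a contraction for $\|\cdot\|_\ell$. By Cauchy--Schwarz, $\Theta_{|X|}(t)\lesssim(\ell/t)^{1/2}\|X\|_\ell$ for $0<t\leq\ell$. The second term is thus $O(\sqrt\ell\,E(v,r)\|X\|_\ell)$, and we use \eqref{eq:E}.

(ii) On $[v/2,v]$ we have $|\Theta_X|+v|\Theta_X'|\lesssim\|X\|_v$. Hence $c=\Theta_X(v)$ and $|U_vX(r)-c|\lesssim(r/v)\|X\|_v$ for $r<v/4$, which gives an acceptable contribution. For $r\geq v/4$, the weight in $\|\cdot\|_\ell^2$ is at most $C(\ell/v)^{1/4}$ times the weight in $\|\cdot\|_v^2$, and we use (i).

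(iii) Let $\ell=1$ and $\|X\|_{L^2}=1$. The first term in \eqref{eq:U} has norm $O(v^{-1/2})$. Moreover, $\Theta_{|X|}(t)\lesssim\min(t^{-1/2},t^{-1})\leq t^{-\theta}$. By homogeneity, it remains to check that $\cM[t_+^{-\theta}](1,\cdot)\in L^2(0,3)$. As a function of $2r$, this is a multiple of the convolution of $y_+^{-1/2}$ with $(1-y)^{-\theta}y^{-1/2}\one_{(0,1)}(y)$. The latter lies in $L^p$ for some $p>1$, so Young's inequality applies.
\end{proof}

\begin{lemma}[Propagation from a cone]\label{lem:restart}
Let $z$ be a radial distributional solution of the free wave equation on $\{v>a\}\subseteq\R^{1+2}$. Suppose that $v\mapsto z|_v$ is continuous from $[a,\infty)$ to $L^2(\mathrm{d}r)$, with locally uniformly bounded support. Then $z=U_{\cdot-a}(z|_a)$. Furthermore, for $v,v'>0$,
\begin{equation}\label{eq:semigroup}
U_vU_{v'}=U_{v+v'},\qquad U_v1=1,\qquad U_vE(v',\cdot)=E(v+v',\cdot).
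\end{equation}
\end{lemma}

\begin{proof}
After averaging over forward time translations, we may assume that $z$ is smooth up to $v=a$. With $X=z|_a$, we have $\mathcal{L}(\one_{\{v>a\}}z)=-\delta(v-a)\,r(2r\partial_r+1)X$. Hence
\[
z|_{a+v}(r)=-\int G(v,r,r')\big(2r'X'(r')+X(r')\big)\dd r'.
\]
We integrate by parts. If $r_*>0$, then $G(v,r,r_*+)=1/(2\sqrt{rr_*})$, and the boundary term is the first term in \eqref{eq:U}. The identity $(2r'\partial_{r'}+1)(t+2r')^{-1/2}=t(t+2r')^{-3/2}$ gives the second term.

The same computation shows that $U_{\cdot}X$ is a free wave for $X\in C_c^\infty((0,\infty))$, so the semigroup property follows by density. If $v\geq2r$, then $U_v1(r)=\cM[1]=1$. If $v<2r$, the second term of $U_v1(r)$ equals $\frac1\pi\int_0^v\sqrt{(v-y)/y}\,(2r-y)^{-1}\dd y=1-\sqrt{r_*/r}$. Finally, $U_vG(v',\cdot,r')=G(v+v',\cdot,r')$ by the first part, and $\sqrt{2r'}\,G$ increases to $E$ as $r'\to\infty$.
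\end{proof}

On time intervals which are short compared with the cutoff, Gronwall's inequality is sufficient. Let $n_\ell(X):=\int_\ell^\infty|X(r)|r^{-3/2}\dd r$.

\begin{lemma}[Short times]\label{lem:gronwall}
Let $|p|\leq k^2\one_{r\geq\ell}$ and $w=\gamma-\cG_a[pw]$. For $v\in[a,a+\ell]$, we have
\[
\big|(w-\gamma)|_v(r)\big|\lesssim\sup_{a\leq v'\leq a+\ell}n_\ell(\gamma|_{v'})\int_0^\ell E(s,r)\dd s .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Gbound}, the left-hand side is $\lesssim\int_a^vE(v-v',r)\,n_\ell(w|_{v'})\dd v'$. By \eqref{eq:E}, we have $n_\ell(E(s,\cdot))\leq1/\ell$ for $s\leq\ell$. Thus $n_\ell(w|_v)\leq n_\ell(\gamma|_v)+C\ell^{-1}\int_a^vn_\ell(w|_{v'})\dd v'$, and the claim follows.
\end{proof}

\subsection{A norm for perturbations}

\begin{definition}
Let $I=[a,a+\ell]$. For a function $\gamma$ on $\{v\in I\}$, we set
\[
\|\gamma\|_I:=\inf\big\{\|X\|_\ell+|H(a,0)|+\ell^\alpha[H]_\alpha\colon\ \gamma=U_{\cdot-a}X+H\big\},
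\]
where $[H]_\alpha$ is the $\alpha$-H\"older seminorm of $H$ as a function of $(v,r)\in I\times[0,\infty)$.
\end{definition}

Since $2\alpha<1/4$, Lemma \ref{lem:U}(i) gives
\begin{equation}\label{eq:trace}
\big\|\gamma|_{a+\ell}\big\|_\ell+\sup_{v\in I}\big\|\one_{r\geq\ell}\,\gamma|_v\big\|_\ell\lesssim\|\gamma\|_I .
\end{equation}
The next lemma says that perturbations look like constants at smaller scales.

\begin{lemma}\label{lem:zoom}
Let $I=[a,a+L]$ and $J=[b,b+\ell]\subseteq I$. If $b-a\geq\ell$, then $c(\gamma):=\gamma|_b(0+)$ satisfies
\begin{equation}\label{eq:zoom}
|c(\gamma)|+\Big(\frac{b-a}\ell\Big)^\alpha\|\gamma-c(\gamma)\|_J\lesssim\Big(\frac L{b-a}\Big)^{1/2}\|\gamma\|_I .
\end{equation}
If $b=a$ or $b-a\geq\ell$, then $\|\gamma\|_J\lesssim\big(L/(b-a+\ell)\big)^{1/2}\|\gamma\|_I$.
\end{lemma}

\begin{proof}
Let $\gamma=U_{\cdot-a}X+H$ and $c_1=U_{b-a}X(0+)$. By \eqref{eq:semigroup}, we have
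\[
\gamma-c(\gamma)=U_{\cdot-b}(U_{b-a}X-c_1)+(H-H(b,0))
\]
on $J$. Now \eqref{eq:zoom} follows from Lemma \ref{lem:U}(ii) and the comparison of $\|X\|_{b-a}$ with $\|X\|_L$. The last claim follows from \eqref{eq:zoom}, or directly from the definition if $b=a$.
\end{proof}

\section{The Gaussian measure and regularized Gibbs measures}\label{sec:gaussian}

\subsection{Incoming radiation}
Let $W$ be a two-sided Brownian motion and let $c_0$ be independent and uniform on $[0,2\pi)$. Let $\cF_v$ be generated by $c_0$ and the increments of $W$ before $v$. We define
\begin{equation}\label{eq:lin}
\lin|_v(r):=c_0+\sigma\int_\R\big(E(v-v',r)-E(-v',1)\big)\dd W(v').
\end{equation}
The Fourier transform of $t_+^{-1/2}$ has squared modulus $\pi/|\omega|$, and $\cM$ maps $e^{i\omega t}$ to $J_0(\omega r)e^{i\omega t}$. Hence the increments of $\lin$ are those of a stationary Gaussian field with the formal covariance
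\begin{equation}\label{eq:cov}
\sigma^2\int_0^\infty J_0(\omega r)J_0(\omega r')\cos\big(\omega(t-t')\big)\frac{\mathrm{d}\omega}\omega .
\end{equation}
This is the radial kernel of $\beta^{-1}(-\Delta)^{-1}\cos((t-t')\sqrt{-\Delta})$. Therefore $\lin$ is the free wave whose data have the law $\mu^0_\beta$. By Kolmogorov's criterion, it is continuous on $\R\times(0,\infty)$. From \eqref{eq:cov}, we also obtain
\begin{equation}\label{eq:var}
\E\big|\lin(t,r)-\lin(0,\rho)\big|^2\lesssim\log\Big(2+\frac{|t|+r}\rho+\frac\rho r\Big).
\end{equation}
Let $Z_a|_v:=\sigma\int_a^vE(v-v',\cdot)\dd W(v')$, which is independent of $\cF_a$. For $a\geq0$, the function $\lin|_a$ is $\cF_a$-measurable, and \eqref{eq:semigroup} and the stochastic Fubini theorem yield
\begin{equation}\label{eq:linrestart}
\lin=U_{\cdot-a}(\lin|_a)+Z_a\qquad\text{on }\{v\geq a\}.
\end{equation}

\subsection{Integration by parts}
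A \emph{cutoff} is a Borel function $\chi\colon(0,\infty)\to[0,1]$ with compact support. For a continuous function $g(t,r)$, let $\phi=\phi^\chi[g]$ be the solution of the Volterra equation
\begin{equation}\label{eq:duhamel}
\phi=g-\cG[\one_{t>0}\,\chi f(\phi)].
\end{equation}
An \emph{observable} is a functional $B(g)=\langle\psi,b(\phi^\chi[g])\rangle$, where $b$ is smooth and $2\pi$-periodic, and $\psi$ is bounded with compact support in $[0,\infty)\times(0,\infty)$. It depends only on the values of $g$ on a compact set $\mathcal{K}$. It is smooth on $C(\mathcal{K})$, with bounded derivatives for each fixed $\chi$. We set
\[
p_B:=\one_{t>0}\,\chi f'(\phi),\qquad q_B:=\psi\,b'(\phi).
\]
The gradient of $B$ with respect to $\mathrm{d}m$ is $\nabla B=(1+p_B\cG^*)^{-1}q_B$. Equivalently,
\begin{equation}\label{eq:wB}
\nabla B=q_B-p_Bw_B,\qquad w_B:=\cG^*\nabla B .
\end{equation}
The number $w_B(y)$ is the linear response of $B$ to a unit source at the point $y$. The Poisson bracket is $\{P,B\}:=\langle\nabla P,(\cG-\cG^*)\nabla B\rangle$. For two observables, possibly with different cutoffs, \eqref{eq:wB} gives
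\begin{equation}\label{eq:bracket}
\{P,B\}=\langle w_P,q_B\rangle-\langle q_P,w_B\rangle+\langle(p_P-p_B)w_P,w_B\rangle .
\end{equation}
If $\psi\in C_c^\infty(\{t>0\})$, we define
\begin{equation}\label{eq:DB}
\dot B:=-\langle\partial_t\psi,b(\phi)\rangle,\qquad\mathsf{D}B:=\dot B+\int_0^\infty w_B(0,r)\,\chi(r)f(g(0,r))\frac{\mathrm{d}r}r .
\end{equation}
Finally, let $\mathcal{V}_\chi(g):=\int\chi(r)V(g(0,r))\dd r/r$.

\begin{lemma}[KMS identity]\label{lem:kms}
Let $B$ be an observable with $\psi\in C_c^\infty(\{t>0\})$. Let $P$ be a smooth function of $\mathcal{V}_\chi$ and of finitely many observables. Then, for $g=\lin$,
\[
\E[P\,\mathsf{D}B]=\sigma^2\,\E\{P,B\}.
\]
\end{lemma}

\begin{proof}
If $g$ is smooth, differentiating \eqref{eq:duhamel} in time gives
\[
(1+\cG p_B)\partial_t\phi=\partial_tg-\cG[\delta(t)\chi f(g)].
\]
Pairing with $\nabla B$, we obtain $\langle\nabla B,\partial_tg\rangle=\mathsf{D}B$.

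Let $g_M$ be $c_0$ plus the smooth stationary Gaussian field whose covariance is \eqref{eq:cov} with $\omega$ restricted to $[1/M,M]$. The covariance of $g_M(t,r)$ and $\partial_tg_M(t',r')$ is $\sigma^2\Gamma_M$, where
\[
\Gamma_M=\int_{1/M}^MJ_0(\omega r)J_0(\omega r')\sin(\omega(t-t'))\dd\omega .
\]
By Gaussian integration by parts, $\E[P\langle\nabla B,\partial_tg_M\rangle]=\sigma^2\E\langle\nabla P,\Gamma_M\nabla B\rangle$. The term containing the Hessian of $B$ vanishes, since $\Gamma_M$ is antisymmetric.

All functionals are invariant under $g\mapsto g+2\pi$, and $c_0$ is uniform. We may therefore subtract from $g_M$ the value of its Gaussian part at a fixed point. After this, $g_M$ converges in law in $C(\mathcal{K})$ to $\lin$, again by Kolmogorov's criterion. The kernel $\Gamma_M$ is a spectral truncation of $\sin((t-t')\sqrt{-\Delta})/\sqrt{-\Delta}$, which is the kernel of $\cG-\cG^*$. These truncations are locally uniformly bounded on $L^2(r\dd r)$ and converge strongly. Since $P$, $\mathsf{D}B$ and the gradients are bounded and continuous in $g$, we can let $M\to\infty$.
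\end{proof}

\begin{corollary}[Regularized Gibbs measures]\label{cor:inv}
For all $\beta>0$ and all cutoffs $\chi$, the probability measure proportional to $e^{-\beta\mathcal{V}_\chi}\mu^0_\beta$ is invariant under the flow of $\mathcal{L}\phi+\chi f(\phi)=0$.
\end{corollary}

\begin{proof}
Let $P=e^{-\beta\mathcal{V}_\chi}$. Let $B_1,\dots,B_n$ be observables with cutoff $\chi$ and smooth test functions in $\{t>0\}$, and let $F$ be smooth on $\R^n$. Since $\nabla P=-\beta P\,\delta(t)\chi f(g)$, we have $\sigma^2\{P,B_i\}=P(\mathsf{D}B_i-\dot B_i)$. We apply Lemma \ref{lem:kms} to $P\,\partial_iF(B_1,\dots,B_n)$ and $B_i$, and sum over $i$. The terms $\partial_i\partial_jF\,\{B_j,B_i\}$ cancel, which leaves $\E[P\sum_i\partial_iF\,\dot B_i]=0$. This is the derivative of $\E[PF]$ under forward time translation of the test functions. Hence the law of $e^{i\phi}$ on $\{t>0\}$ is stationary. Thus the flow preserves the measure for positive times, and by invertibility for all times.
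\end{proof}

\section{Uniform stability}\label{sec:stability}

In this section, $\chi=\chi(t,r)$ is any Borel function with values in $[0,1]$ which vanishes for $r$ outside of a compact subset of $(0,\infty)$. No constant depends on $\chi$.

A \emph{background} is a deterministic Borel function $g$ on $\{v\geq a\}$. Let $\varphi_a[g]$ be the solution of
\begin{equation*}
\varphi=g+Z_a-\cG_a[\chi f(\varphi)].
\end{equation*}
By \eqref{eq:Gbound} and Picard iteration, it exists, is unique, and is adapted to $(\cF_v)$. For $I=[a,b]$, we define the nonlinear increment and the restarted background by
\begin{equation*}
Y_I[g]:=-\big(\cG_a[\chi f(\varphi_a[g])]\big)\big|_b,\qquad R_{a,b}\,g:=g+Z_a-Z_b+U_{\cdot-b}Y_I[g].
\end{equation*}
By Lemma \ref{lem:restart}, we have $\varphi_a[g]=\varphi_b[R_{a,b}\,g]$ on $\{v\geq b\}$. Since $R_{a,b}\,g$ is $\cF_b$-measurable, every estimate which is uniform in the background can be applied to it after conditioning on $\cF_b$. Since $f$ has period $\pi$,
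\begin{equation}\label{eq:periodic}
Y_I[g+\pi]=Y_I[g],\qquad R_{a,b}(g+\pi)=R_{a,b}\,g+\pi .
\end{equation}
The whole setting is invariant under translations in $v$ and under scaling, if $\chi$ is transformed accordingly.

The main result of this section is the following estimate.

\begin{proposition}[Uniform stability]\label{prop:stability}
For every $\eta>0$ there exists $\sigma_0=\sigma_0(k,\eta)$ such that, for all $\sigma\geq\sigma_0$ and $\ell>0$,
\begin{equation}\label{eq:S}
\tn{Y_I[g+\gamma]-Y_I[g]}_\ell\leq\eta\,\|\gamma\|_I\qquad\text{for all }g,\ \gamma,\text{ and }I\text{ of length }\ell.
\end{equation}
\end{proposition}

We write $\mathrm{S}(\ell)$ for the statement \eqref{eq:S}. The proof is given in Subsection \ref{sec:induction}, after two lemmas.

\subsection{A single scale}

\begin{lemma}\label{lem:single}
If $\sigma\geq2$ and $\chi$ vanishes for $r<\ell$, then $\mathrm{S}(\ell)$ holds with $\eta=C\sigma^{-3/16}$.
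\end{lemma}

\begin{proof}
Let $I=[0,1]$, $D=\|\gamma\|_I$, $\varphi=\varphi_0[g]$, $\varphi'=\varphi_0[g+\gamma]$, and $w=\varphi'-\varphi$. By \eqref{eq:trace} and Lemma \ref{lem:gronwall}, we have $\|\one_{r\geq1}w|_v\|_1\lesssim D$ for $v\in I$. By Cauchy--Schwarz, it follows that
\begin{equation}\label{eq:tail}
n_M(w|_v)\lesssim M^{-3/8}D\qquad\text{for }M\geq1 .
\end{equation}
Let $S=\chi(f(\varphi')-f(\varphi))$ and $\tau=\sigma^{-1}$. Let $\bar S|_v=\E[S|_v\mid\cF_{v-\tau}]$ for $v>\tau$, and $\bar S|_v=0$ otherwise. By \eqref{eq:Gbound}, a source $X$ on the cone $v$, supported in $r\geq1$, contributes at most $Ce(v)\,n_1(X)$ to the norm $\|\cdot\|_1$ on the cone $1$. Here $e(v)=\|E(1-v,\cdot)\|_1$ belongs to $L^2(0,1)$. The contributions of $S-\bar S$ from two cones more than $\tau$ apart are orthogonal. Hence
\[
\tn{(\cG_0[S-\bar S])|_1}_1^2\lesssim D^2\iint_{|v-v'|\leq\tau}e(v)e(v')\dd v\dd v'\lesssim\tau D^2 .
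\]

To estimate $\bar S$, we fix a point with $v>\tau$ and $r\geq1$, and restart at $v-\tau$. At this point, $\varphi=\bar\varphi+Z+\zeta$ and $\varphi'=\bar\varphi'+Z+\zeta'$. Here $\bar\varphi,\bar\varphi'$ are $\cF_{v-\tau}$-measurable, $Z=Z_{v-\tau}$, and $\zeta,\zeta'$ are the Duhamel integrals over $[v-\tau,v]$. By \eqref{eq:E} and \eqref{eq:tail},
\[
\operatorname{Var}Z\geq\frac{\sigma^2\tau}{2r},\qquad|\zeta|+|\zeta'|\lesssim\tau,\qquad|\zeta'-\zeta|\lesssim\tau r^{-1/2}D .
\]
Thus
\[
f(\varphi')-f(\varphi)=f(\bar\varphi'+Z)-f(\bar\varphi+Z)+O\big(\tau|\bar\varphi'-\bar\varphi|+\tau r^{-1/2}D\big).
\]
Since $\E f(x+Z)=e^{-2\operatorname{Var}Z}f(x)$ and $\bar\varphi'-\bar\varphi=w-(\zeta'-\zeta)$, we obtain
\[
|\bar S|\lesssim(e^{-\sigma/r}+\tau)|w|+\tau r^{-1/2}D .
\]
Using \eqref{eq:tail} with $M=1$ and $M=\sigma^{1/2}$, we conclude that $n_1(\bar S|_v)\lesssim\sigma^{-3/16}D$.
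\end{proof}

\subsection{Averaging the phase}
We first record what $\mathrm{S}(1)$, with $\eta\leq1$, implies on a longer interval $[0,N]$, where $N$ is an integer. Let $g_j=R_{0,j}\,g$ and $g_j'=R_{0,j}(g+\gamma)$, and set
\[
Y_j:=Y_{[j,j+1]}[g_j']-Y_{[j,j+1]}[g_j],\qquad z_j:=Y_{[0,j]}[g+\gamma]-Y_{[0,j]}[g].
\]
Then
\begin{equation}\label{eq:chain}
g_j'-g_j=\gamma+U_{\cdot-j}z_j,\qquad z_j=\sum_{i<j}U_{j-1-i}Y_i,\qquad\tn{Y_j}_1\leq\eta\big(\|\gamma\|_{[j,j+1]}+\tn{z_j}_1\big).
\end{equation}
By Lemma \ref{lem:U}, Lemma \ref{lem:zoom}, and induction on $j$,
\begin{equation}\label{eq:crude}
\tn{z_j}_1\leq C_N\,\eta\,\|\gamma\|_{[0,N]}\qquad\text{for }j\leq N .
\end{equation}

Let $\Psi$ be a bounded measurable function of the background on $\{v\in J\}$, with values in a Hilbert space. We call $\Psi$ \emph{$\Lambda$-admissible on $J$} if $\Psi(g+\pi)=\Psi(g)$ and $\|\Psi(g+\gamma)-\Psi(g)\|\leq\Lambda\|\gamma\|_J$ for all $g$ and $\gamma$. The next lemma is the key step of the argument.

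\begin{lemma}[Averaging]\label{lem:averaging}
Let $\sigma\geq1$ and suppose that $\mathrm{S}(\ell)$ holds with $\eta\leq1$. Let $K\geq1$ be an integer, $b=a+K\ell$, $J=[b,b+\ell]$, and $I=[a,b+\ell]$. If $\Psi$ is $\Lambda$-admissible on $J$, then $\widetilde\Psi(g):=\E\Psi(R_{a,b}\,g)$ is $\widetilde\Lambda$-admissible on $I$, where
\[
\widetilde\Lambda\lesssim\Lambda\,\big(K^{-\alpha}+C_K\eta+\sigma^{-1}\big).
\]
\end{lemma}

\begin{proof}
Periodicity follows from \eqref{eq:periodic}. Let $\ell=1$, $a=0$, $R=R_{0,K}$, and $\nu=K^{-\alpha}+C_K\eta$. We use \eqref{eq:chain}, \eqref{eq:crude}, and \eqref{eq:zoom}. Since any multiple of $\pi$ may be subtracted from the background, we obtain
\begin{equation}\label{eq:star}
\big(\E\|\Psi(R(g+\gamma))-\Psi(Rg)\|^2\big)^{1/2}\lesssim\Lambda\big(\nu\|\gamma\|_I+\operatorname{dist}(c(\gamma),\pi\Z)\big),
\end{equation}
where $c(\gamma)=\gamma|_K(0+)$.

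It remains to treat the constant $c(\gamma)$. Let $h=(2\sigma\sqrt K)^{-1}\one_{[0,K]}$, so that $\|h\|_{L^2}=(2\sigma)^{-1}$. Replacing $\mathrm{d}W$ by $\mathrm{d}W+c\,h\dd v$ has the same effect on $Rg$ as replacing $g$ by $g+cH$, where
\[
H=\cM\big[K^{-1/2}\big(t_+^{1/2}-(t-K)_+^{1/2}\big)\big].
\]
We have $c(H)=1$ and $\|H\|_I\lesssim1$. Define $F(c):=\widetilde\Psi(g+cH)$. Applying \eqref{eq:star} to the perturbations $\gamma-c(\gamma)H$ and $\pi H$, we obtain
\begin{equation}\label{eq:F1}
\big\|\widetilde\Psi(g+\gamma)-F(c(\gamma))\big\|\lesssim\Lambda\nu\|\gamma\|_I,\qquad\sup_{c\in\R}\|F(c+\pi)-F(c)\|\lesssim\Lambda\nu .
\end{equation}
Fix $c\in\R$ and let $\Xi=\Psi(R(g+cH))-\Psi(Rg)$. By \eqref{eq:star}, its $L^2$-norm is $\lesssim\Lambda(1+\nu)|c|$. By the Cameron--Martin theorem,
\[
F(c+x)-F(x)=\E\big[\Xi\,e^{x\int h\dd W-x^2\|h\|_{L^2}^2/2}\big].
\]
For $x\in[0,\pi]$, the exponential differs from $1$ by $O(\sigma^{-1})$ in $L^2$. Therefore,
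\[
\big\|\big(F(c+x)-F(x)\big)-\big(F(c)-F(0)\big)\big\|\lesssim\Lambda(1+\nu)\sigma^{-1}|c| .
\]
We average this over $x\in[0,\pi]$ and use the identity
\[
\int_0^\pi\big(F(c+x)-F(x)\big)\dd x=\int_0^c\big(F(x+\pi)-F(x)\big)\dd x .
\]
Together with \eqref{eq:F1}, it gives $\|F(c)-F(0)\|\lesssim\Lambda(\nu+\sigma^{-1})|c|$. Since $|c(\gamma)|\lesssim\|\gamma\|_I$, the claim now follows from the first estimate in \eqref{eq:F1}.
\end{proof}

\subsection{Induction on scales}\label{sec:induction}

\begin{proof}[Proof of Proposition \ref{prop:stability}]
We choose a large integer $N$, then take $\eta$ small depending on $N$, and then $\sigma$ large depending on $N$ and $\eta$. We show that $\mathrm{S}(\ell)$ implies $\mathrm{S}(N\ell)$. This suffices, since Lemma \ref{lem:single} gives $\mathrm{S}(\ell)$ for all $\ell$ below the support of $\chi$.

Let $\ell=1$, $I=[0,N]$, and $\|\gamma\|_I=1$. With the notation of \eqref{eq:chain}, we need to prove that $\tn{z_N}_N\leq\eta$. Let
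\[
K=\lfloor\sqrt N\rfloor,\qquad\theta=0.99,\qquad d_j=\Big(\frac N{j+1}\Big)^{1/2}.
\]
We take $\eta$ so small that $C_N\eta\leq1$. By \eqref{eq:chain}, \eqref{eq:crude}, and Lemma \ref{lem:zoom}, the norm of $g_j'-g_j$ on $[j,j+1]$ is $O(d_j)$ in $L^2(\mathbb{P})$. In particular, $\tn{Y_j}_1\lesssim\eta d_j$.

\emph{Step 1: The outer part.} By finite speed of propagation, $\one_{r\geq2}Y_j$ does not change if $\chi$ is replaced by $\one_{r\geq1}\chi$. By Lemma \ref{lem:single}, the terms $\one_{r\geq2}Y_j$ contribute at most $C_N\sigma^{-3/16}$ to $\tn{z_N}_N$.

\emph{Step 2: Fluctuations of the inner part.} Let $\widetilde Y_j=\one_{r<2}Y_j$. For $X$ supported in $(0,2]$, Lemma \ref{lem:U}(iii) gives
\[
\|U_{N-1-j}X\|_N\lesssim e_j\|X\|_1,\qquad e_j:=N^{-1/2}(N-j)^{1/2-\theta}.
\]
The terms with $j\leq2K$ thus contribute at most
\[
C\eta\sum_{j\leq2K}e_jd_j\lesssim\eta\,K^{1/2}N^{1/2-\theta}\lesssim\eta N^{-1/5}.
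\]
For $j>2K$, let $M_j=\E[\widetilde Y_j\mid\cF_{j-K}]$. The terms $U_{N-1-j}(\widetilde Y_j-M_j)$ are orthogonal when their indices differ by more than $K$. They contribute at most
\[
C\eta\Big(K\sum_{j<N}e_j^2d_j^2\Big)^{1/2}\lesssim\eta\big(KN^{1-2\theta}\log N\big)^{1/2}\lesssim\eta N^{-1/5}.
\]

\emph{Step 3: The mean of the inner part.} By $\mathrm{S}(1)$ and \eqref{eq:periodic}, the function $\Psi(g)=\E[\one_{r<2}Y_{[j,j+1]}[g]]$ is $\eta$-admissible on $[j,j+1]$ for the norm $\|\cdot\|_1$. With $\widetilde\Psi$ as in Lemma \ref{lem:averaging}, we have $M_j=\widetilde\Psi(g'_{j-K})-\widetilde\Psi(g_{j-K})$. Since $j>2K$, Lemma \ref{lem:zoom} and \eqref{eq:crude} show that the norm of $g'_{j-K}-g_{j-K}$ on $[j-K,j+1]$ is $O(d_j)$ in $L^2(\mathbb{P})$. Hence
\[
\tn{M_j}_1\lesssim\eta\,d_j\big(K^{-\alpha}+C_K\eta+\sigma^{-1}\big).
\]
Since $\sum_{j<N}e_jd_j\lesssim N^{1-\theta}$ and $N^{1-\theta}K^{-\alpha}\lesssim N^{-1/25}$, the three steps together give
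\[
\tn{z_N}_N\leq C\eta N^{-1/25}+C_N\,\eta\,(\eta+\sigma^{-1})+C_N\sigma^{-3/16}.
\]
With the parameters chosen in the stated order, this is at most $\eta$.
\end{proof}

\subsection{Two consequences}
The first consequence bounds the influence of a small region.

\begin{corollary}\label{cor:influence}
Let $0<\kappa<1/8$ and let $\sigma$ be large depending on $k$ and $\kappa$. Let $X$ be supported in $(0,\ell]$, where $\ell\leq T$, and let $w=\varphi_a[g+U_{\cdot-a}X]-\varphi_a[g]$. Then
\[
\int_0^T\big(\E\|w|_{a+L}\|^2_{L^2(\mathrm{d}r)}\big)^{1/2}\dd L\lesssim_{\kappa,T}\ell^{1/2-\kappa}\|X\|_{L^2(\mathrm{d}r)} .
\]
The same estimate holds for the solution of the equation linearized at $\varphi_a[g]$.
\end{corollary}

\begin{proof}
The function $w|_{a+L}$ is the sum of $U_LX$ and the difference in \eqref{eq:S}, and it is supported in $(0,\ell+L/2]$. After restarting at $a+L$, the backgrounds differ by $U_{\cdot-a-L}(w|_{a+L})$. For every $L$, we have
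\begin{equation}\label{eq:onestep}
\tn{w|_{a+L}}_L\lesssim\|X\|_L .
\end{equation}
For $L\leq\ell$, this bounds the integrand by $C(\ell/L)^{5/8}\|X\|_{L^2}$.

For $L=M\ell$ with $M\geq2$, Lemma \ref{lem:U}(iii) with $\theta=1-\kappa/2$ and \eqref{eq:S} give
\[
\tn{w|_{a+L}}_L\lesssim_\kappa(M^{-\theta}+\eta)\|X\|_\ell .
\]
If $M$ is fixed and large and $\eta\leq1/M$, we obtain the bound $M^{-1+\kappa}\|X\|_\ell$, and the new perturbation is supported in $(0,M\ell]$. We iterate over steps of length $M\ell,M^2\ell,\dots$, and use \eqref{eq:onestep} for a last step of length comparable to $L$. This gives $\tn{w|_{a+L}}_L\lesssim_\kappa(\ell/L)^{1-\kappa}\|X\|_\ell$ for all $L\geq\ell$. The integrand is then $\lesssim_\kappa(\ell/L)^{1/2-\kappa}\|X\|_{L^2}$, and we integrate in $L$. The linearized estimate follows by Fatou's lemma.
\end{proof}

The second consequence shows that small scales forget their past.

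\begin{corollary}\label{cor:memory}
There exists an integer $K=K(k)\geq1$ such that the following holds for all sufficiently large $\sigma$. Let $O$ be a bounded real functional with $O(X+\pi)=O(X)$ and $|O(X)-O(X')|\leq\|X-X'\|_\epsilon$. If $\tau=(K+1)^n\epsilon$ for an integer $n\geq0$, then
\[
\big|\E\,O\big(\varphi_a[U_{\cdot-a}X]|_{a+\tau}\big)-\E\,O\big(\varphi_a[0]|_{a+\tau}\big)\big|\lesssim(\epsilon/\tau)^{\alpha/2}\|X\|_\tau .
\]
\end{corollary}

\begin{proof}
Let $v=a+\tau$. By \eqref{eq:trace} and \eqref{eq:S}, the function $g\mapsto\E\,O(\varphi_{v-\epsilon}[g]|_v)$ is $C$-admissible on $[v-\epsilon,v]$. We fix $K$ large, and then take $\eta$ and $\sigma^{-1}$ small, so that Lemma \ref{lem:averaging} gives $\widetilde\Lambda\leq(K+1)^{-\alpha/2}\Lambda$. It remains to apply that lemma $n$ times.
\end{proof}

\section{Removal of the cutoff}\label{sec:removal}

From now on, $\kappa:=1/2000$. We choose $\beta_0$ so small that $\beta_0k^2\leq10^{-4}$ and that Corollaries \ref{cor:influence} and \ref{cor:memory} hold for all $\beta\leq\beta_0$.

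We fix $b\in\{\cos,\sin\}$, a time $t_1>0$, and a test function $\psi$ with
\begin{equation}\label{eq:psi}
\psi\in C_c^\infty\big(\{t>0,\ |t-t_1|<r/2\}\big).
\end{equation}
We also fix $R$ such that $t+r<R$ on the support of $\psi$. A \emph{cutoff at scale $\epsilon$} is a cutoff which vanishes outside of $(\epsilon,R)$ and equals one on $[4\epsilon,R)$. By finite speed of propagation, the truncation at $R$ does not affect
\[
B_\chi:=\langle\psi,b(\phi^\chi)\rangle .
\]
We regard $B_\chi$ as a function of the initial data, by taking $g$ in \eqref{eq:duhamel} to be their free evolution. The data can be truncated by
\[
T_\rho(\phi_0,\phi_1):=\big(\phi_0(\max(r,\rho)),\ \one_{r>\rho}\,\phi_1\big).
\]
In this section, expectations refer to $\mu^0_\beta$, that is, to $g=\lin$.

\begin{proposition}\label{prop:cauchy}
Let $\epsilon$ and $\rho$ be small, and let $\chi_0,\chi_1,\chi$ be cutoffs at scale $\epsilon$. Then
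\begin{align}
\E|B_{\chi_1}-B_{\chi_0}|&\lesssim\epsilon^{1/800},\label{eq:cauchy}\\
\E|B_\chi-B_\chi\circ T_\rho|&\lesssim\rho^{1/2}\log^2(1/\epsilon).\label{eq:truncation}
\end{align}
\end{proposition}

Before the proof, we establish two lemmas. Let $\phi=\phi^\chi[\lin]$. By \eqref{eq:linrestart} and Lemma \ref{lem:restart}, we have for $a\geq0$ that
\begin{equation}\label{eq:markov}
\phi=\varphi_a\big[U_{\cdot-a}(\phi|_a)\big]\qquad\text{on }\{v\geq a\},
\end{equation}
where Section \ref{sec:stability} is used with the function $\one_{t>0}\,\chi(r)$. Since $f$ is bounded, \eqref{eq:Gbound} gives
\begin{equation}\label{eq:apriori}
|\phi-\lin|\lesssim\log^2(1/\epsilon)\qquad\text{on }\{v\leq R\}.
\end{equation}
The bound \eqref{eq:apriori} holds for any function $g$ in place of $\lin$.

\begin{lemma}[Response to a point source]\label{lem:response}
For $B=B_\chi$ and all $y=(t',r')$ with $t'\geq0$ and $\epsilon\leq r'\leq R$, we have $\E|w_B(y)|^2\lesssim\epsilon^{-4\kappa}$.
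\end{lemma}

\begin{proof}
Let $v'=t'+r'$, which we may assume to be less than $R$. We have $w_B(y)=\langle q_B,w\rangle$, where $w=\gamma-\cG[p_Bw]$ and $\gamma|_v=G(v-v',\cdot,r')$. Hence $|w_B(y)|\lesssim\int_{v'}^R\|w|_v\|_{L^2(\mathrm{d}r)}\dd v$.

For $v\in[v',v'+\epsilon]$, the function $w|_v$ is supported in $(0,2r']$, and $n_\epsilon(\gamma|_v)\lesssim\epsilon^{-1}r'^{-1/2}$. Lemma \ref{lem:gronwall} with $\ell=\epsilon$, together with \eqref{eq:E} and \eqref{eq:Gbound}, gives
\[
\|w|_v\|_{L^2(\mathrm{d}r)}\lesssim r'^{-1/2}\log^{1/2}\big(2r'/(v-v')\big).
\]
This range of $v$ therefore contributes $O(1)$. For $v\geq a:=v'+\epsilon$, the function $w$ solves the linearized equation with perturbation $U_{\cdot-a}(w|_a)$, and $w|_a$ is $\cF_a$-measurable. By \eqref{eq:markov} and Corollary \ref{cor:influence} with $\ell=2r'$, this range contributes $O(r'^{-\kappa}\log^{1/2}(1/\epsilon))$ in $L^2(\mathbb{P})$.
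\end{proof}

Let $\chi_s=(1-s)\chi_0+s\chi_1$ for $s\in[0,1]$. We introduce the variation of the action
\begin{equation*}
\cA_s:=\big\langle\one_{0<t<t_1}(\chi_1-\chi_0),\,V(\phi^{\chi_s})\big\rangle .
\end{equation*}

\begin{lemma}[Concentration of the action]\label{lem:action}
Uniformly in $s$, we have $\operatorname{Var}\cA_s\lesssim\epsilon^{1/50}$.
\end{lemma}

\begin{proof}
Let $\phi=\phi^{\chi_s}$. We write $\cA_s=\int_0^RO_v(\phi|_v)\dd v$, where
\[
O_v(X)=\int_\epsilon^{4\epsilon}\one_{0<v-r<t_1}\,(\chi_1-\chi_0)(r)\,V(X(r))\frac{\mathrm{d}r}r .
\]
Up to a constant factor, $O_v$ satisfies the hypotheses of Corollary \ref{cor:memory}. Choose $\tau=(K+1)^n\epsilon$ comparable to $\epsilon^{1/2}$. By \eqref{eq:var} and \eqref{eq:apriori}, we have $\tn{\phi|_a}_\tau\lesssim\log^2(1/\epsilon)$ for $0\leq a\leq R$. For $v\geq\tau$, \eqref{eq:markov} and Corollary \ref{cor:memory} show that $\E[O_v(\phi|_v)\mid\cF_{v-\tau}]$ differs from a constant by $O(\epsilon^{1/40}\log^2(1/\epsilon))$ in $L^1$. Since the $O_v$ are uniformly bounded, the same bound holds for the covariance of $O_v(\phi|_v)$ and $O_{v'}(\phi|_{v'})$ when $|v-v'|\geq\tau$. The remaining pairs $(v,v')$ have measure $O(\tau)$.
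\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cauchy}]
\emph{Proof of \eqref{eq:cauchy}.} Let $B_s=B_{\chi_s}$ and $A=B_1-B_0$. Differentiating \eqref{eq:duhamel} in $s$, we obtain
\[
\partial_sB_s=-\big\langle\one_{t>0}(\chi_1-\chi_0)f(\phi^{\chi_s}),\,w_{B_s}\big\rangle .
\]
By \eqref{eq:psi}, the support of $\psi$ is spacelike separated from $\{t=t_1,\ r\leq4\epsilon\}$ for small $\epsilon$. Therefore $w_{B_s}$ vanishes on $\{t\geq t_1,\ r\leq4\epsilon\}$, and $w_{\cA_s}$ vanishes on the support of $\psi$. Since $\cA_s$ and $B_s$ have the same cutoff, \eqref{eq:bracket} shows that
\begin{equation}\label{eq:kubo}
\partial_sB_s=\{\cA_s,B_s\}.
\end{equation}
The set $\{0\leq t\leq R,\ \epsilon\leq r\leq R\}$ has $m$-measure $O(\log(1/\epsilon))$. Hence Lemma \ref{lem:response}, \eqref{eq:bracket}, and \eqref{eq:DB} give
\begin{equation}\label{eq:losses}
\big(\E|\partial_sB_s|^2\big)^{1/2}+\E|\mathsf{D}B_s|+\E|\{A,B_s\}|\lesssim\epsilon^{-5\kappa}.
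\end{equation}

Let $\lambda=\epsilon^{1/200}$. Let $\vartheta$ be smooth with $\vartheta(x)=x$ for $|x|\leq\lambda$, $|\vartheta|\leq2\lambda$, and $|\vartheta'|\leq1$. Below, $\vartheta$ and $\vartheta'$ are evaluated at $\cA_s-\E\cA_s$. Lemma \ref{lem:kms} with $P=A\vartheta$, the Leibniz rule, and \eqref{eq:kubo} yield
\[
\E[A\,\vartheta'\,\partial_sB_s]=\beta\,\E[A\,\vartheta\,\mathsf{D}B_s]-\E[\vartheta\,\{A,B_s\}].
\]
Since $|A|\lesssim1$, the right-hand side is $O(\lambda\epsilon^{-5\kappa})$ by \eqref{eq:losses}. By Lemma \ref{lem:action} and Chebyshev's inequality, the event $\{\vartheta'\neq1\}$ has probability $O(\lambda^2)$. Hence $\E[A(1-\vartheta')\partial_sB_s]$ is also $O(\lambda\epsilon^{-5\kappa})$. Integrating in $s$, we obtain
\[
\E A^2=\int_0^1\E[A\,\partial_sB_s]\dd s\lesssim\lambda\,\epsilon^{-5\kappa}=\epsilon^{1/400}.
\]

\emph{Proof of \eqref{eq:truncation}.} Let $\gamma$ be the free wave with the data $\one_{r<\rho}(\phi_0-\phi_0(\rho),\phi_1)$, extended by zero to $t<0$. Then $\lin-\gamma$ is the free evolution of the truncated data for $t>0$. The field $\gamma$ is $\cF_\rho$-measurable and supported in $r\leq\rho+t$. It is independent of $\lin-\gamma-\phi_0(\rho)$, so its variance and the variances of its increments in $\{t>0\}$ are bounded by those of $\lin-\phi_0(\rho)$. With $a=2\rho$, it follows from \eqref{eq:var} that $\E\|\gamma|_a\|_{L^2(\mathrm{d}r)}^2\lesssim\rho$. Lemma \ref{lem:restart}, applied to mollifications in time which converge in mean square, gives $\gamma=U_{\cdot-a}(\gamma|_a)$ on $\{v\geq a\}$.

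Consequently, the two solutions restart at $a$ from $\cF_a$-measurable backgrounds which differ by $U_{\cdot-a}X$, with $X$ supported in $(0,2\rho]$. By \eqref{eq:apriori}, we have $\E\|X\|_{L^2(\mathrm{d}r)}\lesssim\rho^{1/2}\log^2(1/\epsilon)$. For small $\rho$, the support of $\psi$ lies in $\{v>a\}$, and Corollary \ref{cor:influence} implies \eqref{eq:truncation}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We write $\mu=\mu_\beta$. Let $\mu^\epsilon$ be the measure from Corollary \ref{cor:inv} with the cutoff $\one_{(\epsilon,1/\epsilon)}$. From $0\leq V\leq k^2/2$ and \eqref{eq:density}, we obtain
\begin{equation}\label{eq:densities}
\frac{\mathrm{d}\mu}{\mathrm{d}\mu^0_\beta}\Big|_{[\rho,R]}\lesssim\rho^{-\beta k^2/2},\qquad\frac{\mathrm{d}\mu^\epsilon}{\mathrm{d}\mu^0_\beta}\leq\epsilon^{-\beta k^2}.
\end{equation}
The operator $-\frac1{2\beta}\partial_x^2+\beta V$ has a spectral gap. By the Feynman--Kac formula, it follows that
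\begin{equation}\label{eq:TV}
\big\|(\mu^\epsilon-\mu)|_{[\sqrt\epsilon,R]}\big\|_{\mathrm{TV}}\to0\qquad\text{as }\epsilon\to0,\text{ for every fixed }R.
\end{equation}

\emph{Step 1: Convergence of observables.} Let $\chi$ and $\chi'$ be cutoffs at scale $\epsilon$, and let $\rho_j=2^{-j}\sqrt\epsilon$. Under $\mu$, we have $|\phi_0(r)|\lesssim1+|\log r|$ almost surely, and $\one_{r>\rho}\phi_1$ converges in mean square in $H^{-1}_\loc(\R^2)$ as $\rho\to0$. Hence $T_{\rho_j}$ converges to the identity in $L^2_\loc\times H^{-1}_\loc$, and $B_\chi\circ T_{\rho_j}\to B_\chi$, in probability. The function $B_\chi\circ T_\rho$ depends only on the data in $[\rho,R]$. Telescoping, and using \eqref{eq:truncation} and \eqref{eq:densities}, we obtain
\begin{equation}\label{eq:telescope}
\E_\mu|B_\chi-B_\chi\circ T_{\rho_0}|\lesssim\sum_{j\geq0}\rho_j^{1/2-\beta k^2/2}\log^2(1/\epsilon)\lesssim\epsilon^{1/5}.
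\end{equation}
Similarly, Proposition \ref{prop:cauchy} and \eqref{eq:densities} give
\[
\E_\mu|B_\chi\circ T_{\rho_0}-B_{\chi'}\circ T_{\rho_0}|\lesssim\epsilon^{1/800-\beta k^2/4}.
\]
Altogether, $\E_\mu|B_\chi-B_{\chi'}|\lesssim\epsilon^{1/1000}$. This applies to any two profiles rescaled by parameters in $[\epsilon,2\epsilon]$, and it is summable over dyadic $\epsilon$. Thus $\langle\psi,e^{i\phi^\epsilon}\rangle$ converges in $L^1(\mu)$, and the limit does not depend on the profile.

By a partition of unity and time reversal, the same holds for all $\psi\in C_c^\infty(\{t\neq0,\ r>0\})$. The unit ball of $L^\infty$ is compact and metrizable in the weak-$*$ topology. Therefore $e^{i\phi^\epsilon}$ converges in probability in this topology to a limit $\xi$, which is a measurable function of the data.

\emph{Step 2: The law of the limit.} Let $\tilde\phi^\epsilon$ be the solution with the cutoff $\one_{(\epsilon,1/\epsilon)}$ and data of law $\mu^\epsilon$. It is stationary modulo $2\pi$ by Corollary \ref{cor:inv}. By \eqref{eq:truncation} and \eqref{eq:densities}, the estimate \eqref{eq:telescope} also holds with $\mu^\epsilon$ in place of $\mu$. Together with \eqref{eq:TV}, this shows that $e^{i\tilde\phi^\epsilon}$ converges in law to $\xi$ in the weak-$*$ topology.

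Fix $t_0\in\R$ and $0<\delta<M$, and consider the diamond
\[
\mathcal{D}=\{\delta+|t-t_0|\leq r\leq M-|t-t_0|\}.
\]
For small $\epsilon$, the function $\tilde\phi^\epsilon$ solves \eqref{eq:wm} on $\mathcal{D}$. There it is determined by its data on $[\delta,M]$ at time $t_0$, through a map which does not depend on $\epsilon$. It is almost surely continuous, since $\lin$ is. By stationarity and \eqref{eq:TV}, its law on $\mathcal{D}$ converges in total variation to the law of the local solution of \eqref{eq:wm} with $\mu$-distributed data at time $t_0$.

The interiors of these diamonds cover $\R\times(0,\infty)$, so the laws of $e^{i\tilde\phi^\epsilon}$ are tight on $C(\R\times(0,\infty))$. It follows that $\xi=e^{i\phi}$ almost surely, where $\phi$ is a continuous solution of \eqref{eq:wm} on $\R\times(0,\infty)$. Moreover, $\phi$ is stationary modulo $2\pi$, and $(\phi,\partial_t\phi)(t_0)$ has the law $\mu$ for every $t_0$.

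Since $|\xi|=1$, the weak convergence of $e^{i\phi^\epsilon}$ is strong convergence in $L^2_\loc$. This gives $u^\epsilon\to u$. On $\{r>2\epsilon+|t|\}$, the solution $\phi^\epsilon$ agrees with all solutions with smaller parameters, and hence with $\phi$. Thus $\phi$ attains the given data, which completes the proof of (i).

\emph{Step 3: The flow.} We have already shown that $\Phi_t$ preserves $\mu$. Let $\mathfrak{S}$ denote the solution map. Almost surely, $\phi$ equals $\mathfrak{S}$ applied to its data at time zero. By stationarity, $\phi(t'+\cdot)$ almost surely equals $\mathfrak{S}$ applied to the data of $\phi$ at time $t'$. This is the identity $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$. Finally, scaling by $\lambda$ preserves $\mu$ and maps solutions of \eqref{eq:reg} with parameter $\epsilon$ to solutions with parameter $\epsilon/\lambda$. Letting $\epsilon\to0$, we obtain $\Phi_t\circ\mathsf{S}_\lambda=\mathsf{S}_\lambda\circ\Phi_{\lambda t}$. \qed

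\begin{thebibliography}{BDNY24}

\bibitem[Bou94]{Bou94}
J.~Bourgain. Periodic nonlinear Schr\"odinger equation and invariant measures. \emph{Comm. Math. Phys.}, 166:1--26, 1994.

\bibitem[Bou96]{Bou96}
J.~Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.}, 176:421--445, 1996.

\bibitem[BB14]{BB14}
J.~Bourgain and A.~Bulut. Invariant Gibbs measure evolution for the radial nonlinear wave equation on the 3d ball. \emph{J. Funct. Anal.}, 266, 2014.

\bibitem[Bri22]{Bri22}
B.~Bringmann. On Gibbs measures and topological solitons of exterior equivariant wave maps. arXiv:2210.00537, 2022.

\bibitem[Bri24]{Bri24}
B.~Bringmann. Invariant Gibbs measures for $(1+1)$-dimensional wave maps into Lie groups. Preprint, 2024.

\bibitem[BDNY24]{BDNY24}
B.~Bringmann, Y.~Deng, A.~R. Nahmod, and H.~Yue. Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation. \emph{Invent. Math.}, 236, 2024.

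\bibitem[BLS24]{BLS24}
B.~Bringmann, J.~L\"uhrmann, and G.~Staffilani. The wave maps equation and Brownian paths. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem[BJ22]{BJ22}
Z.~Brze\'zniak and J.~Jendrej. Statistical mechanics of the wave maps equation in dimension $1+1$. arXiv:2206.13605, 2022.

\bibitem[BT08]{BT08}
N.~Burq and N.~Tzvetkov. Random data Cauchy theory for supercritical wave equations II: a global existence result. \emph{Invent. Math.}, 173:477--496, 2008.

\bibitem[Dav07]{Dav07}
A.~M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, 2007.

\bibitem[DNY24]{DNY24}
Y.~Deng, A.~R. Nahmod, and H.~Yue. Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two. \emph{Ann. of Math.}, 200, 2024.

\bibitem[FS81]{FS81}
J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.}, 81:527--602, 1981.

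\bibitem[GV75]{GV75}
G.~Gallavotti and E.~Verboven. On the classical KMS boundary condition. \emph{Nuovo Cimento B}, 28:274--286, 1975.

\bibitem[HM06]{HM06}
M.~Hairer and J.~C. Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.}, 164:993--1032, 2006.

\bibitem[JP98]{JP98}
V.~Jak\v{s}i\'c and C.-A. Pillet. Ergodic properties of classical dissipative systems I. \emph{Acta Math.}, 181:245--282, 1998.

\bibitem[JL21]{JL21}
J.~Jendrej and A.~Lawrie. Soliton resolution for energy-critical wave maps in the equivariant case. arXiv:2106.10738, 2021.

\bibitem[KST08]{KST08}
J.~Krieger, W.~Schlag, and D.~Tataru. Renormalization and blow up for charge one equivariant critical wave maps. \emph{Invent. Math.}, 171:543--615, 2008.

\bibitem[Kub57]{Kub57}
R.~Kubo. Statistical-mechanical theory of irreversible processes I. \emph{J. Phys. Soc. Japan}, 12:570--586, 1957.

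\bibitem[L\^e20]{Le20}
K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.}, 25, 2020.

\bibitem[MV94]{MV94}
H.~P. McKean and K.~L. Vaninsky. Statistical mechanics of nonlinear wave equations. In \emph{Trends and Perspectives in Applied Mathematics}. Springer, 1994.

\bibitem[RR12]{RR12}
P.~Rapha\"el and I.~Rodnianski. Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems. \emph{Publ. Math. IH\'ES}, 115:1--122, 2012.

\bibitem[RS10]{RS10}
I.~Rodnianski and J.~Sterbenz. On the formation of singularities in the critical $O(3)$ $\sigma$-model. \emph{Ann. of Math.}, 172:187--242, 2010.

\bibitem[Zhi94]{Zhi94}
P.~E. Zhidkov. An invariant measure for a nonlinear wave equation. \emph{Nonlinear Anal.}, 22:319--325, 1994.

\end{thebibliography}

\end{document}
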